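\documentclass{amsart}
\usepackage{amssymb,mathtools,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\title[The Batchelor scale for the Pierrehumbert flow]{On the Batchelor scale conjecture for the Pierrehumbert flow with random amplitudes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Batchelor scale conjecture for the Pierrehumbert flow, an IID sequence of alternating sinusoidal shears on the two-torus, whenever the amplitudes have a bounded, compactly supported density. Every mean zero solution of the advection-diffusion equation almost surely decays at an exponential rate that is bounded above and below independently of the diffusivity $\kappa$. Equivalently, the time averaged length scale of the solution is of order $\sqrt\kappa$. The proof compares quenched Fourier coefficients with the annealed two-point motion, and combines this with a subharmonicity property of a single shear.
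\end{abstract}

\maketitle

\section{Introduction}

\subsection{Quenched and annealed decay of passive scalars}
Let $u$ be a divergence free vector field on $\TT^2=(\R/2\pi\Z)^2$, let $0<\kappa\le 1$, and let $f$ be a mean zero solution of
\begin{equation}\label{eq:AD}
\partial_tf+u\cdot\nabla f=\kappa\Delta f .
\end{equation}
Writing $\|\cdot\|$ for the $L^2$ norm, the energy identity reads
\begin{equation}\label{eq:energy}
-\frac{d}{dt}\log\|f\|=\kappa\,\frac{\|\nabla f\|^2}{\|f\|^2}.
\end{equation}
Batchelor \cite{Bat59} predicted that in a smooth chaotic flow, stirring and diffusion balance at the length $\sqrt\kappa$. By \eqref{eq:energy}, the exponential decay rate of $\|f\|$ should then stay away from both $0$ and $\infty$ as $\kappa\to0$. This statement is called the \emph{Batchelor scale conjecture}; see Miles and Doering \cite{MD18}. Its standard test case is the random sequence of shears introduced by Pierrehumbert \cite{Pie94}; see \cite{HV05} for numerical and asymptotic evidence. The purpose of this paper is to prove the conjecture for this flow, with random phases and amplitudes.

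One half of the conjecture is well understood. Exponential mixing for the Pierrehumbert flow was proved in \cite{BCZG23}. Decay at a rate bounded away from $0$ was proved in \cite{BBPS21} for the stochastic Navier--Stokes equations and in \cite{CIS25} for random shears. See \cite{BC26} for the spectrum of the forced problem.

The other half asks for a \emph{lower} bound on $\|f\|$. For a general Lipschitz flow one only has a double exponential bound \cite{Poo96,MD18}, and superexponential decay does occur \cite{Row25}. Hairer, Punshon-Smith, Rosati and Yoo \cite{HPRY24} bounded the rate by a negative power of $\kappa$ for the stochastic Navier--Stokes equations. The closest results to ours concern velocities that are white in time. Chemnitz and Chemnitz \cite{CC} obtained a uniform bound for a model with four Fourier modes by applying It\^o's formula to the logarithm of the energy in the lowest modes. Stacy \cite{Sta26} extended this to more general sets of modes and initial data. Their argument is infinitesimal in time, so that each mode interacts only with its neighbors. A shear that is frozen for a unit of time couples each mode to infinitely many others, and these may be far larger than the mode one is following. We know of no earlier exponential lower bound for the Pierrehumbert flow.

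For the upper bound we use the method of DeWitt and Dolgopyat \cite{DD25}, which goes back to \cite{DKK04}. The second moment of a quenched Fourier coefficient is an annealed correlation of the two-point motion, so that estimates for the two-point motion become almost sure estimates, one basis function at a time. In \cite{DD25} the passage is made with Chebyshev's inequality and gives upper bounds. For lower bounds, we use that each coefficient is an entire function of the random phase. This costs something at every step. The cost is affordable when the lowest modes are very small compared with $\|f\|$, because the dissipation is then larger still.

In the remaining regime we need an estimate with bounded cost. We obtain it from the observation that, without diffusion, two consecutive coefficients solve a $\bar\partial$-equation in the complex amplitude of the shear. Lower bounds for Lyapunov exponents through subharmonicity are due to Herman \cite{Her83}. The idea of following the expected logarithm of a few Fourier modes appears in \cite{CC}, and in Rowan's construction of a fast dynamo \cite{Row26}.

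\subsection{Definitions}
\begin{definition}\label{def:flow}
Let $A_n,\theta_n$, $n\ge0$, be independent. Suppose that each $\theta_n$ is uniform on $[0,2\pi]$, and that the $A_n$ have a common bounded density supported in $[0,A_*]$. The \emph{Pierrehumbert flow} is given for $n\le t<n+1$ by
\[
u(t,x)=\begin{cases}(A_n\cos(x_2+\theta_n),\,0),& n\text{ even},\\ (0,\,A_n\cos(x_1+\theta_n)),& n\text{ odd}.\end{cases}
\]
\end{definition}

The amplitudes need not be small or large, and they may be confined to an arbitrarily short interval. A sign of $A_n$ can be absorbed into $\theta_n$.

\begin{definition}
The \emph{quenched exponent} of a nonzero mean zero function $f_0\in L^2(\TT^2)$ is
\[
\lambda_\kappa(f_0)=\lim_{t\to\infty}t^{-1}\log\|f(t)\|\in[-\infty,0],
\]
where $f$ solves \eqref{eq:AD} with $f(0)=f_0$. The limit exists almost surely by Theorem~\ref{thm:ruelle}.
\end{definition}

\subsection{Statements of main results}
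\begin{theorem}\label{thm:main}
For the flow of Definition \ref{def:flow} there are constants $0<c<C<\infty$, depending only on the law of the amplitudes, with the following property. For every $\kappa\in(0,1]$ and every nonzero mean zero $f_0\in L^2(\TT^2)$, almost surely
\[
-C\le\lambda_\kappa(f_0)\le-c .
\]
\end{theorem}

The new part is the first inequality. In particular, the top Lyapunov exponent of \eqref{eq:AD} is bounded below uniformly in $\kappa$. The second inequality is of the kind proved in \cite{CIS25}; we include a short proof that covers our amplitudes. Combining the theorem with \eqref{eq:energy} and $\|f\|^2\le\|f\|_{\dot H^{-1}}\|\nabla f\|$ gives the length scale.

\begin{corollary}
In the setting of Theorem \ref{thm:main}, almost surely
\[
\frac c\kappa\le\lim_{t\to\infty}\frac1t\int_0^t\frac{\|\nabla f\|^2}{\|f\|^2}\,ds\le\frac C\kappa,
\qquad
\limsup_{t\to\infty}\frac1t\int_0^t\frac{\|f\|^2}{\|f\|_{\dot H^{-1}}^2}\,ds\le\frac C\kappa .
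\]
\end{corollary}

We do not prove that $\lambda_\kappa$ converges as $\kappa\to0$. Also, a deterministic amplitude is not covered by Theorem \ref{thm:main}. We treat it only when stirring and diffusion alternate (Remark \ref{rem:pulsed}).

\subsection{Structure of the paper}
Section \ref{sec:examples} shows why second moments alone cannot give the theorem, and Section \ref{sec:prelim} contains preliminaries. Section \ref{sec:twopoint} treats the two-point motion and the upper bound. In Section \ref{sec:quenched} we turn the two-point identity into quenched lower bounds. Section \ref{sec:subharmonic} proves the subharmonicity estimates, which we use in Section \ref{sec:norm} to build a weighted norm that cannot decay quickly. The lower bound is proved in Section \ref{sec:proof}.

\section{Counterexamples}\label{sec:examples}
An annealed upper bound always gives a quenched one. For lower bounds this fails already for products of numbers.

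\begin{example}
Let $Y_n$ be IID and equal to $1$ or $e^{-1/\kappa}$ with probability $1/2$ each. Then $\E(Y_1\cdots Y_n)^2\ge2^{-n}$ for all $\kappa$, while the almost sure exponent is $-1/(2\kappa)$.
\end{example}

The same can happen to a single Fourier coefficient under a single shear.

\begin{example}\label{ex:one}
Let $\kappa=0$, and fix $A$ that is not a zero of any Bessel function $J_q$. Apply one horizontal shear to $e^{ix_1}F(x_2)$. The new coefficient of $e^{ix_1}$ is
\[
X(\theta)=\sum_q(-i)^qJ_q(A)e^{-iq\theta}\hat F(q).
\]
We may choose $F$ so that $X=(1+\cos\theta)^n$. The old coefficient then satisfies $|\hat F(0)|\ge2^n/(2n+1)$, but the mean of $\log|X|$ is $-n\log2$. So a bound for one coefficient must depend on the size of the other modes, as in Section \ref{sec:quenched}. In Section \ref{sec:subharmonic} we will see that two consecutive coefficients behave much better.
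\end{example}

\section{Preliminaries}\label{sec:prelim}
Constants $C,c>0$ depend only on the law of the amplitudes and may change from line to line. The pair $(A,\theta)$ has the law of $(A_0,\theta_0)$. We write $\E_\theta$ for the average over $\theta$ alone, and $\|Y\|_8=(\E|Y|^8)^{1/8}$. For $k\in\Z^2$, $|k|$ is the maximum norm. Finally,
\[
\Lambda=\log(20/\kappa).
\]

\subsection{Complex analysis}
The next two lemmas are classical in substance.

\begin{lemma}\label{lem:harnack}
Let $\Omega\subset\CC$ be an open disc or strip, let $z_0\in\Omega$, and let $\xi$ have a bounded density on a compact segment of $\Omega$. There is $C=C(\Omega,z_0,\xi)$ such that every holomorphic $g$ on $\Omega$ with $|g|\le1$ and $g(z_0)\neq0$ satisfies
\[
\big\|\log|g(\xi)|\big\|_8\le C\big|\log|g(z_0)|\big| .
\]
\end{lemma}
\begin{proof}
Write $-\log|g|=v+\sum_jG(\cdot,z_j)$, where $v\ge0$ is harmonic, $G$ is the Green function, and the $z_j$ are the zeros of $g$. By Minkowski's inequality we may treat each term separately. Fix a domain $U\Subset\Omega$ containing $z_0$ and the segment. Harnack's inequality handles $v$ and the terms with $z_j\notin U$. If $z_j\in U$, then $G(z_0,z_j)\ge c$ and $\|G(\xi,z_j)\|_8\le C$.
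\end{proof}

Let $X\not\equiv0$ be entire and $2\pi$-periodic, with $|X|\le e^B$ on the strip $|\operatorname{Im}\theta|\le1$. Centering a period at a real maximum of $|X|$, we get
\begin{equation}\label{eq:strip}
\big\|B-\log|X(\theta)|\big\|_8\le C\big(B-\log\max_{\R}|X|\big).
\end{equation}

\begin{lemma}[Logarithmic derivative]\label{lem:logder}
For such $X$ put $h=B-\E_\theta\log|X|$. Then for every $r>0$,
\[
\E_\theta\log\Big(1+\frac{|X'|}{r|X|}\Big)\le\log\Big(1+\frac{1+h}{r}\Big)+C.
\]
\end{lemma}
\begin{proof}
Each real interval $I$ of length $1/4$ contains a point $z_0$ with $B-\log|X(z_0)|\le Ch$. By Jensen's formula, $X$ has $n\le Ch$ zeros $z_j$ with $|z_j-z_0|\le1/2$. Landau's lemma \cite[\S3.9, Lemma $\alpha$]{Tit86} states that in this situation
\[
\Big|\frac{X'(z)}{X(z)}-\sum_j\frac1{z-z_j}\Big|\le C(1+h)\qquad\text{for }|z-z_0|\le1/4.
\]
On the real line, the sum over the zeros in the closed lower half plane is the boundary value of the Cauchy transform of a positive measure of mass at most $n$. The rest of the sum is the conjugate of such a function. By Kolmogorov's weak type inequality, the whole sum exceeds $t$ in modulus on a set of measure at most $Cn/t$. Summing over intervals $I$ covering a period gives $\E_\theta|X'/X|^{1/2}\le C(1+h)^{1/2}$. Now use $\log(1+x)\le2\log(1+\sqrt x)$ and the concavity of the logarithm.
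\end{proof}

\subsection{One step of the flow}
We identify a mean zero function with its Fourier coefficients $f(p,q)$, so that $f(0,0)=0$, and normalize $\|f\|^2=\sum|f(p,q)|^2$. A horizontal step preserves $p$. It acts on the \emph{row} $F(x)=\sum_qf(p,q)e^{iqx}$ by $e^{H_p}$, where
\[
H_p=-ipA\cos(x+\theta)+\kappa(\partial_x^2-p^2).
\]
Let $b_p(l,q)$ be the matrix of $e^{H_p}$ at $\theta=0$. It is symmetric and depends on $A$ and $\kappa$. Let $T$ be a horizontal step followed by the exchange of the two coordinates:
\begin{equation}\label{eq:T}
Tf(l,p)=\sum_qe^{i(l-q)\theta}\,b_p(l,q)\,f(p,q).
\end{equation}
Up to this exchange, the solution of \eqref{eq:AD} at time $n$ is $f_n=T_{n-1}\cdots T_0f_0$, where the $T_n$ are independent copies of $T$. We write $T^0$ and $b_p^0$ for the same objects with $\kappa=0$.

The energy estimate gives $\|e^{H_p}\|\le e^{-\kappa p^2}$ for real $\theta$, and $\|e^{H_p}\|\le\exp(A_*|p|e^{|\operatorname{Im}\theta|})$ for complex $\theta$. In particular,
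\begin{equation}\label{eq:heat}
|f_{n+1}(l,p)|\le e^{-\kappa p^2}\|f_n\|,\qquad
\|f_{n+2}\|^2\le\sum_{l,p}e^{-2\kappa l^2}|f_{n+1}(l,p)|^2 .
\end{equation}

\begin{lemma}\label{lem:entries}
Let $0\le\kappa\le1$, $p\ne0$, $n=|l-q|$ and $N=\max(|p|,|q|,|l|)$. Then
\begin{equation}\label{eq:upperentry}
|b_p(l,q)|\le e^{|pA|}\,|pA|^n/n!
\end{equation}
for all complex $A$. For random $A$,
\begin{equation}\label{eq:lowerentry}
\big\|\log|b_p(l,q)|\big\|_8\le C\big(n\log(2+n/|p|)+N+\kappa N^2\big).
\end{equation}
\end{lemma}
\begin{proof}
Expand $e^{H_p}$ in powers of $A$ by Duhamel's formula. The term of order $j$ has norm at most $|pA|^j/j!$ and moves frequencies by at most $j$. This gives \eqref{eq:upperentry}. It also shows that
\[
b_p(l,q)=e^{2A_*|p|}\,\frac{(|p|A)^n}{n!}\,g(A),
\]
where $g$ is entire and $|g|\le1$ for $|A|\le2A_*$. Only the monotone path from $q$ to $l$ contributes to the term of order $n$, and along it the heat factors are at least $e^{-2\kappa N^2}$. Thus $|g(0)|\ge2^{-n}e^{-2\kappa N^2-2A_*|p|}$. Now apply Lemma \ref{lem:harnack} to $g$, and use $n!\le n^n$, $\|\log A\|_8\le C$ and $|b_p|\le1$.
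\end{proof}

\subsection{Probability}
For $\kappa>0$ the operator $T$ is compact, so the following applies.

\begin{theorem}[Ruelle \cite{Rue82}]\label{thm:ruelle}
Let $T_n$ be IID compact contractions of a separable Hilbert space. Then almost surely, for every vector $v$, the sequence $n^{-1}\log\|T_{n-1}\cdots T_0v\|$ converges in $[-\infty,0]$.
\end{theorem}

\section{The two-point motion}\label{sec:twopoint}
Here we show that the two-point motion has a spectral gap, and deduce the upper bound by the argument of \cite{DD25}. Parseval's identity in $\theta$ applied to \eqref{eq:T} gives
\begin{equation}\label{eq:twopoint}
\E_\theta|Tf(l,p)|^2=\sum_q|b_p(l,q)|^2\,|f(p,q)|^2 .
\end{equation}
Thus the array $\E|f_n(k)|^2$ evolves by a deterministic operator $\mathcal P$. This operator applies the symmetric substochastic matrix $P_p=(\E|b_p(l,q)|^2)_{l,q}$ to row $p$, and then exchanges the coordinates. It is the Fourier transform of the transition operator for the separation of two particles.

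\begin{proposition}\label{prop:gap}
On $\ell^2(\Z^2\setminus\{0\})$ we have $\|\mathcal P^2\|\le1-c$, uniformly in $\kappa$.
\end{proposition}
\begin{proof}
We claim that for $p\neq0$ and $g\in\ell^2(\Z)$,
\begin{equation}\label{eq:cone}
\sum_{|q|\le|p|}|g(q)|^2\le C\big(\|g\|^2-\|P_pg\|^2\big)+\tfrac14\|g\|^2 .
\end{equation}
Since $\|P_p\|\le e^{-2\kappa p^2}$, we may assume that $\kappa p^2$ is less than a small constant. Put $\hat g(z)=\sum g(q)e^{iqz}$ and $J(r)=\E J_0(rA)$. Let $B,B'$ be independent Brownian motions with generator $\kappa\partial_x^2$. The Feynman--Kac formula for two particles gives
\[
\widehat{P_pg}(z)=e^{-2\kappa p^2}\,\E\big[J(|p\zeta|)\,\hat g(z')\big],
\]
where $z'=z+B_1-B_1'$ and $\zeta=\int_0^1(e^{i(z+B_t)}-e^{iB'_t})\,dt$. With probability at least $1/2$ both paths stay within $1/(100|p|)$ of the origin. On this event $|p\zeta|\ge1/30$ whenever $1/(8|p|)\le|z'|\le\pi$. Moreover $\sup_{r\ge1/30}|J(r)|<1$. Applying Jensen's inequality and changing variables from $z$ to $z'$, we find
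\[
\|g\|^2-\|P_pg\|^2\ge c\int_{1/(8|p|)\le|z|\le\pi}|\hat g(z)|^2\,dz .
\]
The operator that restricts $\hat g$ to $|z|<1/(8|p|)$ and then to the frequencies $|q|\le|p|$ has squared Hilbert--Schmidt norm at most $1/8$. This proves \eqref{eq:cone}.

Now $\mathcal P^2=P'P$, where $P$ applies the matrices $P_p$ to rows and $P'$ applies them to columns. Suppose that $\|h\|=1$, $g=Ph$ and $\|P'g\|^2\ge1-\tau$. Then $\|g\|^2\ge1-\tau$, and by symmetry $\|Pg\|\ge\|g\|^2$. So $\|g\|^2-\|Pg\|^2$ and $\|g\|^2-\|P'g\|^2$ are both at most $\tau$. Summing \eqref{eq:cone} over all rows and columns gives $\|g\|^2\le C\tau+\frac12\|g\|^2$. Hence $\tau\ge c$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main}]
Let $\|f_0\|=1$. By Proposition \ref{prop:gap}, $\E|f_n(k)|^2\le Ce^{-cn}$ for all $k$. By \eqref{eq:heat},
\[
\E\|f_{n+2}\|^2\le\sum_{l,p}e^{-\kappa(l^2+p^2)}\,\E|f_{n+1}(l,p)|\le C\kappa^{-1}e^{-cn/2}.
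\]
Chebyshev's inequality and the Borel--Cantelli lemma finish the proof.
\end{proof}

\section{Quenched lower bounds from annealed ones}\label{sec:quenched}
The identity \eqref{eq:twopoint} has no cancellations, so it bounds the second moment of every output from below by any single input. The next lemma says how much of this survives for a typical phase.

\begin{lemma}\label{lem:transfer}
Let $\|f\|\le1$, $p\neq0$, and $f(p,q)\ne0$. Put $H=-\log|f(p,q)|$ and $H'=-\log|Tf(l,p)|$. Then for every $\tau\ge1$, with $n,N$ as in Lemma \ref{lem:entries},
\[
\|(H'-H)_+\|_8\le C\Big(\frac{H+|p|e^\tau}{\tau}+n\log(2+n/|p|)+N+\kappa N^2\Big).
\]
\end{lemma}
\begin{proof}
Fix $A$, and write $\beta=-\log|b_p(l,q)|$ and $X(\theta)=Tf(l,p)$. Let $M(t)$ be the maximum of $\log|X|$ on $|\operatorname{Im}\theta|\le t$. By \eqref{eq:twopoint}, $M(0)\ge-H-\beta$. The energy estimate gives $M(\tau)\le A_*|p|e^\tau$. By the three lines theorem $M$ is convex, so
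\[
M(1)-M(0)\le(H+\beta+A_*|p|e^\tau)/\tau .
\]
We also have $H'-H\le\beta+M(1)-\log|X(\theta)|$. Apply \eqref{eq:strip} with $B=M(1)$, and then integrate over $A$ using \eqref{eq:lowerentry}.
\end{proof}

We use this to move mass from an arbitrary mode to the mode $(1,1)$. The direct route costs $N\log N$, which is too much for Section \ref{sec:proof}, so we pass through an intermediate frequency.

\begin{lemma}\label{lem:four}
Let $\|f_0\|\le1$, $f_0(k)\ne0$, $H=-\log|f_0(k)|$ and $N=|k|$. Then
\[
\big\|\log|f_4(1,1)|\big\|_8\le C\big(H+N\log\log(N+10)+\kappa N^2\big).
\]
\end{lemma}
\begin{proof}
Write $k=(p,q)$. Let $l=q$ if $|q|\ge|p|$ and $l=p$ otherwise, so that $|l|=N$. Let $N'=\lceil N/\log(N+2)\rceil$. Apply Lemma \ref{lem:transfer} with $\tau=1$, conditionally on the past, along
\[
(p,q)\to(l,p)\to(N',l)\to(1,N')\to(1,1).
\]
The term $n\log(2+n/|p|)$ is $O(N\log\log(N+10))$ at the third step and $O(N)$ at the others. If $p=0$, the first step is just multiplication by $e^{-\kappa q^2}$.
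\end{proof}

In particular, if $f_0\ne0$ then almost surely $f_n(1,1)\neq0$ for all $n\ge4$. Define the \emph{depth} of $f$ and the \emph{dissipation} at step $n$ by
\[
L(f)=\log\frac{\|f\|}{|f(1,1)|},\qquad L_n=L(f_n),\qquad \delta_n=\log\frac{\|f_n\|}{\|f_{n+1}\|}.
\]
Both are nonnegative. The depth can only be large shortly after a large dissipation:

\begin{proposition}\label{prop:depth}
Put $d_n=\delta_n+\delta_{n+1}+\Lambda$. For $1\le j\le8$,
\[
\E L_{n+5}^j\le C\,\E\big[d_n^j+(\log\Lambda)^j(d_n/\kappa)^{j/2}\big].
\]
\end{proposition}
\begin{proof}
By conditioning we may take $n=0$ and $\|f_0\|=1$. By \eqref{eq:heat}, the quantity $\kappa l^2-\log|f_1(l,p)|$ is at least $\kappa(l^2+p^2)$. So it attains its minimum $d$ at some mode $k$, and
\[
\|f_2\|^2\le e^{-d}\sum_{l,p}e^{-\kappa(l^2+p^2)}\le C\kappa^{-1}e^{-d}.
\]
Hence $d\le Cd_0$. The mode $k$ satisfies $-\log|f_1(k)|\le d$ and $N=|k|\le\sqrt{d/\kappa}$. If $d\le\kappa^{-2}$, then $N\log\log(N+10)\le C\sqrt{d/\kappa}\,\log\Lambda$. Otherwise $N\le d^{3/4}$, and $N\log\log(N+10)\le Cd$. Since $L_5\le-\log|f_5(1,1)|$, the claim follows from Lemma \ref{lem:four} applied to $f_1$, conditionally on the first step.
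\end{proof}

\section{Subharmonicity for the inviscid step}\label{sec:subharmonic}
Fix a row $F$ of $f$, with index $p$, and regard its inviscid outputs as functions of $a=Ae^{i\theta}\in\CC$:
\[
X_l(a)=T^0f(l,p)=\frac1{2\pi}\int_0^{2\pi}F(x)\,e^{-ip\operatorname{Re}(ae^{ix})}e^{-ilx}\,dx .
\]
With $\partial=\partial/\partial a$ and $\bar\partial=\partial/\partial\bar a$, we have
\begin{equation}\label{eq:dbar}
X_l(0)=f(p,l),\qquad \partial X_l=-\tfrac{ip}2X_{l-1},\qquad\bar\partial X_l=-\tfrac{ip}2X_{l+1}.
\end{equation}
Since $\partial_\theta=i(a\partial-\bar a\bar\partial)$, it follows that
\begin{equation}\label{eq:recurrence}
\partial_\theta X_l=\tfrac p2\big(aX_{l-1}-\bar aX_{l+1}\big).
\end{equation}

We need a version of Jensen's inequality for approximately holomorphic vectors. It assumes no upper bound on the vector.

\begin{lemma}\label{lem:jensen}
Let $V\colon\CC\to\CC^n$ be smooth, let $\Gamma$ be a constant matrix, and let $\alpha,\beta\ge0$. Suppose that $|\bar\partial V-\Gamma V|\le\alpha|V|$ and $[\Gamma,\Gamma^*]\le\beta I$. Then
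\[
\E_\theta\log|V(Ae^{i\theta})|\ge\log|V(0)|-2\alpha A-\tfrac12(\alpha^2+\beta)A^2 .
\]
\end{lemma}
\begin{proof}
Let $(\cdot,\cdot)$ be the Hermitian product, linear in the first variable. Put $D=\partial+\Gamma^*$ and $\bar D=\bar\partial-\Gamma$. Then
\[
\partial(v,w)=(Dv,w)+(v,\bar Dw),\qquad[\bar D,D]=-[\Gamma,\Gamma^*].
\]
Let $U=DV$, $R=\bar DV$, and $h=|V|^2+\epsilon$ with $\epsilon>0$. We have $\bar\partial\log h=g+(V,U)/h$, where $g=(R,V)/h$ and $|g|\le\alpha$. Differentiating,
\begin{align*}
\partial\frac{(V,U)}h&=\frac{|U|^2+(V,DR)-(V,[\Gamma,\Gamma^*]V)}h-\frac{|(V,U)|^2+(V,U)(V,R)}{h^2},\\
\bar\partial\bar g&=\frac{|R|^2+(V,DR)}h-\frac{|(V,R)|^2+(V,U)(V,R)}{h^2}.
\end{align*}
By the Cauchy--Schwarz inequality, the first line minus the second is at least $-\alpha^2-\beta$. Viewing $g$ as a planar vector field, we obtain
\[
\Delta\log h\ge4\operatorname{div}g-4(\alpha^2+\beta).
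\]
By the divergence theorem, the mean of $\log h$ over $|a|=r$ has derivative at least $-4\alpha-2(\alpha^2+\beta)r$. Integrate in $r$ and let $\epsilon\to0$.
\end{proof}

\begin{proposition}\label{prop:window}
For all $A\le A_*$, $q\in\Z$ and integers $m\ge1$, and for either choice of sign,
\begin{align}
\E_\theta\log\max(|X_q|,|X_{q\pm1}|)&\ge\log|f(p,q)|-C(1+p^2),\label{eq:pair}\\
\E_\theta\log\max_{|l-q|\le4m}|X_l|&\ge\log|f(p,q)|-C(m+p^2/m).\label{eq:window}
\end{align}
\end{proposition}
\begin{proof}
By \eqref{eq:dbar}, the vector $V=(X_l,\overline{X_{l+1}})$ satisfies $|\bar\partial V|=\frac{|p|}2|V|$. Lemma \ref{lem:jensen} with $\Gamma=0$ gives \eqref{eq:pair}.

For \eqref{eq:window}, put $\omega_j=(m^j/j!)^{1/2}$. These weights are largest at $j=m$, and $\omega_{3m}\le2^{-m/2}\omega_m$. Let $q'=q+2m+1$, and let $V=(V^+,V^-)$ with
\[
V_j^+=\omega_jX_{q-m+j},\qquad V_j^-=\omega_j\overline{X_{q'+m-j}},\qquad0\le j\le3m .
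\]
For $j<3m$, \eqref{eq:dbar} gives $\bar\partial V_j^\pm=\mp\frac{ip}2\sqrt{(j+1)/m}\;V^\pm_{j+1}$. Let $\Gamma$ be the matrix of these relations, with zero rows for $j=3m$. Then $[\Gamma,\Gamma^*]$ is diagonal. Its entries equal $p^2/(4m)$ for $j<3m$ and are nonpositive for $j=3m$.

The vector $\bar\partial V-\Gamma V$ has at most two nonzero entries, of moduli $\frac{|p|}2\omega_{3m}|X_{q'}|$ and $\frac{|p|}2\omega_{3m}|X_q|$. On the other hand $|V_m^-|=\omega_m|X_{q'}|$ and $|V_m^+|=\omega_m|X_q|$. So Lemma \ref{lem:jensen} applies with $\alpha^2=\beta=p^2/(4m)$. It remains to note that
\[
|V(0)|\ge\omega_m|f(p,q)|,\qquad|V|\le\omega_m\sqrt{6m+2}\max_{|l-q|\le4m}|X_l| .\qedhere
\]
\end{proof}

\begin{remark}\label{rem:pulsed}
Suppose that stirring and diffusion alternate, so that $T$ is replaced by $e^{\kappa\Delta}T^0$. By \eqref{eq:pair}, the expectation of $\log\max_{|k|=1}|f_n(k)|$ then drops by at most $C$ per step. Hence the top Lyapunov exponent is at least $-C$ for all $\kappa\le1$. This holds for every amplitude law on $[0,A_*]$, including a point mass.
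\end{remark}

\section{A weighted norm}\label{sec:norm}
\subsection{Main estimate}
When diffusion acts during the shear, \eqref{eq:dbar} fails, and a large inviscid output may show up as a large viscous output at a higher frequency. So we must give credit to higher modes, and show that the following steps carry this credit back down. Throughout this section $\kappa$ is sufficiently small. Set
\[
\eps=\tfrac1{20},\qquad\eta=10^{-3},\qquad K_1=400/\eta,\qquad K_0=c_0/\kappa,
\]
where $c_0\in(0,1)$ is chosen in Lemma \ref{lem:compare}. We measure the size of a mode by
\[
\rho(p,q)=(1+4\eta)|p|+|q|+10\big(\eta|q|-|p|\big)_+ .
\]
The last term penalizes modes with small $|p|$, which the next shear hardly moves. Note that $|p|+|q|\le\rho\le1.01(|p|+|q|)$, and that $\rho$ is $10$-Lipschitz in its first variable. Define
\[
w(r)=\eps\int_0^r\log^+\frac{K_0}t\,dt,\qquad
W(k)=\min\Big\{\frac\Lambda4\big(|k|-K_1\big)_+,\ w(\rho(k))\Big\}.
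\]
The function $w$ is concave and nondecreasing. It equals $\eps r(1+\log(K_0/r))$ for $r\le K_0$, and $\eps K_0$ for $r\ge K_0$.

Call $k$ \emph{small} if $W(k)$ equals the first term in the minimum. All modes with $|k|\le K_1$ are small. Since $w(\rho(k))\le2.02\,\eps\Lambda|k|\le\Lambda|k|/8$, small modes satisfy $|k|\le2K_1$. The logarithm of our norm is
\[
\Psi(f)=\max_k\big(\log|f(k)|-W(k)\big),
\]
and it satisfies $\log|f(1,1)|\le\Psi(f)\le\log\|f\|$.

\begin{proposition}\label{prop:norm}
If $f(1,1)\ne0$, then $\E\Psi(Tf)\ge\Psi(f)-C-C\kappa^7L(f)^8$.
\end{proposition}

We will compare both sides with the inviscid quantity
\[
\Psi^0=\max_{|l|+|p|\le K_0}\big(\log|T^0f(l,p)|-W(l,p)-|l|-|p|\big).
\]

\subsection{Removing the diffusion}
\begin{lemma}\label{lem:compare}
If $c_0$ is small enough, then for all $A\le A_*$ and all real $\theta$,
\[
\Psi^0\le\log2+\max\{\Psi(Tf),\ \log\|f\|-\eps K_0\}.
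\]
\end{lemma}
\begin{proof}
Let $\log S$ be the maximum on the right. Fix a row $F$ with index $p$, and put $v=A\cos(x+\theta)$ and $G(t)=e^{-i(1-t)pv}e^{tH_p}F$. Its Fourier coefficients satisfy $G_l(0)=T^0f(l,p)$, $G_l(1)=Tf(l,p)$ and $|G_l(t)|\le\|f\|$. Moreover,
\[
\partial_tG=\kappa\big((\partial_x+i(1-t)pv')^2-p^2\big)G .
\]
Writing $r_l=|l|+|p|$, we deduce that $|G_l'|\le C_1\kappa r_l^2\max_{|j-l|\le2}|G_j|$, with $C_1=C_1(A_*)$.

We claim that if $1\le r_l\le K_0$ and $|j-l|\le2$, then
\begin{equation}\label{eq:slope}
\kappa r_l\,e^{W(j,p)-W(l,p)}\le c_0 .
\end{equation}
If $(l,p)$ is small, the left side is at most $4K_1\kappa e^{\Lambda/2}$, which tends to $0$ with $\kappa$. Otherwise $W(j,p)-W(l,p)\le20w'(r_l)=\log(K_0/r_l)$, and \eqref{eq:slope} follows from $\kappa K_0=c_0$.

Let $Q$ be the supremum of $|G_l(t)|e^{-W(l,p)-(1-t)r_l}$ over $t\in[0,1]$ and $l\in\Z$. It is finite. The terms with $r_l>K_0$ are at most $S$, because $W(l,p)=\eps K_0$ for them. For $1\le r_l\le K_0$, integrate backwards from $t=1$ and use \eqref{eq:slope}:
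\[
|G_l(t)|e^{-W(l,p)}\le S+C_1c_0r_lQ\int_t^1e^{(1-s)(r_l+2)}ds\le e^{(1-t)r_l}\big(S+e^2C_1c_0Q\big).
\]
If $e^2C_1c_0\le1/2$, we conclude that $Q\le2S$. Now take $t=0$.
\end{proof}

\subsection{Returning to low frequencies}
\begin{lemma}\label{lem:descent}
There is $c_1>0$ such that $\E\Psi^0\ge\Psi(f)-C$ whenever $L(f)\le c_1/\kappa$.
\end{lemma}
\begin{proof}
Let $k=(p,q)$ attain the maximum in $\Psi(f)$, and put $X_l=T^0f(l,p)$.

Suppose first that $k$ is small. Apply \eqref{eq:pair} to $q$ and its neighbor in the direction of $0$, or to the pair $\{0,1\}$ if $q=0$. Both outputs satisfy $|(l,p)|\le|k|\le2K_1$, and so $W(l,p)\le W(k)$. This gives the claim.

Suppose from now on that $k$ is not small. Then $K=\rho(k)>K_1$ and $w(K)=W(k)\le L(f)$. By decreasing $c_1$ we can therefore make
\[
s=w'(K)=\eps\log(K_0/K)
\]
as large as we wish. None of the constants below depends on $c_1$. Let $m=\lceil K/\sqrt s\,\rceil\le K$. By \eqref{eq:window},
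\begin{equation}\label{eq:start}
\E\log\max_{|l-q|\le4m}|X_l|\ge\log|f(k)|-CK\sqrt s .
\end{equation}
By the concavity of $w$,
\begin{equation}\label{eq:tangent}
W(l,p)\le W(k)+s\big(\rho(l,p)-K\big).
\end{equation}
We will only use indices $|l|\le5K$, for which $|l|+|p|\le6K\le K_0$. Our aim is to show that
\begin{equation}\label{eq:gain}
\E\Psi^0\ge\Psi(f)+s(\eta K/2-40m)-CK\sqrt s .
\end{equation}
This suffices: since $40m\le40K/\sqrt s+\eta K/10$, the right side exceeds $\Psi(f)$ when $s$ is large.

\medskip\noindent\textbf{Case 1:} $|p|\le\eta|q|/2$. Here the exchange of coordinates alone decreases $\rho$. Indeed $(1+5\eta)|q|+|p|\le K\le2|q|$, so
\[
\rho(q,p)=(1+4\eta)|q|+|p|\le K-\eta K/2 .
\]
Hence $\rho(l,p)\le K-\eta K/2+40m$ for $|l-q|\le4m$. Now \eqref{eq:start} and \eqref{eq:tangent} give \eqref{eq:gain}.

\medskip\noindent\textbf{Case 2:} $|p|>\eta|q|/2$. Here $|p|\ge cK$. We will move the output index to $l_0=\lceil\eta|p|\rceil$, at a cost per unit that is strictly less than $s$. Put
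\[
\gamma=0.97,\qquad D=Ke^{\gamma s},\qquad\sigma=w'(D)=(1-\gamma\eps)s,
\]
and note that $1.01\,\sigma\le\gamma s$.

We first bound $X_l$ for $|l|\le5K$ and $|\operatorname{Im}\theta|\le1$. The tangent line to $w$ at $D$ gives $w(r)\le\eps D+\sigma r$. Since $k$ is a maximizer,
\[
|f(p,j)|\le|f(k)|\,e^{w(\rho(p,j))}\le|f(k)|\,e^{\eps D+\sigma(7K+1.01|j-l|)} .
\]
Therefore \eqref{eq:T} and \eqref{eq:upperentry} give
\[
|X_l|\le2|f(k)|\,e^{\eps D+7K\sigma+A_*K}\sum_{n\ge0}\frac{(A_*Ke^{1+1.01\sigma})^n}{n!}\le e^B,
\]
where $B=\log|f(k)|+CD$.

Next put $h_l=B-\E_\theta\log|X_l|$. By the two-point identity \eqref{eq:twopoint}, $\max_{\theta\in\R}|X_l|\ge|b_p^0(l,q)f(k)|$. So \eqref{eq:strip} gives $h_l\le C\big(D+|\log|b^0_p(l,q)||\big)$. Since $|p|\ge cK$, \eqref{eq:lowerentry} yields $\E h_l\le CD$. By Lemma \ref{lem:logder} and concavity,
\begin{equation}\label{eq:unit}
\E\log\Big(1+\frac{2|\partial_\theta X_l|}{|p|A|X_l|}\Big)\le\E\log\Big(1+\frac2A\Big)+\log\Big(1+\frac{CD}{|p|}\Big)+C\le\gamma s+C .
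\end{equation}

Let $I$ be an interval of at least two integers. Enlarge it by one index beyond its endpoint $l$. By \eqref{eq:recurrence}, this multiplies $\max_{j\in I}|X_j|$ by at most the quantity inside the first logarithm in \eqref{eq:unit}. Starting from $I=\{l_0,l_0+1\}$, we cover the window in \eqref{eq:start} after at most $n=|q|+\eta|p|+8m+1$ enlargements. Thus
\[
\E\log\max(|X_{l_0}|,|X_{l_0+1}|)\ge\log|f(k)|-\gamma sn-CK\sqrt s .
\]
For $l\in\{l_0,l_0+1\}$ we have $\rho(l,p)\le(1+2\eta)|p|+3$, whereas $K\ge(1+4\eta)|p|+|q|$. Consequently
\[
K-\rho(l,p)-\gamma n\ge\eta|p|+(1-\gamma)|q|-12m\ge\eta K/2-12m .
\]
Together with \eqref{eq:tangent}, this proves \eqref{eq:gain}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:norm}}
Normalize $\|f\|=1$, and put $L=L(f)$ and $H'=-\log|Tf(1,1)|$. Then $\Psi(f)\le0$ and $\Psi(Tf)\ge-H'$. By Lemma \ref{lem:transfer}, $\|H'\|_8\le C(1+L)$.

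If $L>c_1/\kappa$, this already gives
\[
\Psi(f)-\E\Psi(Tf)\le C(1+L)\le C+C\kappa^7L^8 .
\]
If $L\le c_1/\kappa$, Lemma \ref{lem:compare} gives
\[
\Psi^0\le\log2+\Psi(Tf)+(H'-\eps K_0)_+\le\log2+\Psi(Tf)+C\kappa^7(H')^8 .
\]
Take expectations and apply Lemma \ref{lem:descent}. \qed

\section{The lower bound}\label{sec:proof}
We can now finish the proof of Theorem \ref{thm:main}. Proposition \ref{prop:norm} bounds the dissipation by a high moment of the depth, while Proposition \ref{prop:depth} bounds the depth by the dissipation. These estimates close because a wide strip in Lemma \ref{lem:transfer} gains a factor $\Lambda$, and Proposition \ref{prop:depth} loses only powers of $\log\Lambda$.

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main}]
Until the last step we assume that $f_0(1,1)\ne0$. Put $Z_n=\log|f_n(1,1)|-\log|f_{n+1}(1,1)|$, so that
\begin{equation}\label{eq:balance}
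L_{n+1}+\delta_n=L_n+Z_n .
\end{equation}
Let $\mathcal F_n$ be generated by the first $n$ steps. By Lemma \ref{lem:transfer}, for each $\tau\ge1$,
\begin{equation}\label{eq:Z}
\E\big[(Z_n)_+^8\mid\mathcal F_n\big]^{1/8}\le C\big(L_n/\tau+e^\tau\big).
\end{equation}
By induction, $L_n$ and $\delta_n$ have finite eighth moments. For a sequence of random variables $Y_n$ we write $\av Y=N^{-1}\sum_{n<N}\E Y_n$. The symbol $o(1)$ refers to $N\to\infty$ with $\kappa$ and $f_0$ fixed. In Steps 1--3 we show that
\begin{equation}\label{eq:goal}
\av\delta\le C+o(1).
\end{equation}

\medskip\noindent\textbf{Step 1.} Let $\kappa$ be small, and put $x_n=\kappa(\delta_n+\Lambda)$. For $j\in\{2,4,8\}$, Proposition~\ref{prop:depth} gives
\begin{equation}\label{eq:a}
\av{(\kappa L)^j}\le C\av{x^j}+C(\log\Lambda)^j\av{x^{j/2}}+o(1).
\end{equation}
For the reverse direction, \eqref{eq:balance} implies
\[
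L_{n+1}^j+\delta_n^j\le L_n^j+C\big(L_n^{j-1}(Z_n)_++(Z_n)_+^j\big).
\]
Apply \eqref{eq:Z} with $\tau=\Lambda/10$, and use $L^{j-1}\kappa^{-1/10}\le L^j/\Lambda+\Lambda^{j-1}\kappa^{-j/10}$. When we sum over $n$ the terms $L_n^j$ telescope, leaving $\av{\delta^j}\le C\Lambda^{-1}\av{L^j}+C\kappa^{-j/5}+o(1)$. Hence
\begin{equation}\label{eq:b}
\av{x^j}\le C\Lambda^{-1}\av{(\kappa L)^j}+C\kappa^{4j/5}+o(1).
\end{equation}

\medskip\noindent\textbf{Step 2.} Insert \eqref{eq:a} into \eqref{eq:b}. Since $\Lambda$ is large, we can absorb the term $\av{x^j}$ on the right and get
\[
\av{x^j}\le C\Lambda^{-1}(\log\Lambda)^j\av{x^{j/2}}+C\kappa^{4j/5}+o(1).
\]
Using this for $j=2,4,8$ in turn,
\[
\av{x^4}+\av{x^8}\le C\Lambda^{-2}(\log\Lambda)^6\av x+C\kappa^{8/5}+o(1).
\]
Then \eqref{eq:a} with $j=8$ gives
\[
\kappa^7\av{L^8}\le C\Lambda^{-2}(\log\Lambda)^{14}\big(\av\delta+\Lambda\big)+C+o(1).
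\]
On the other hand $\log\|f_N\|\ge\Psi(f_N)$, so summing Proposition \ref{prop:norm} over $n<N$ yields
\[
\av\delta\le C+C\kappa^7\av{L^8}+o(1).
\]
The last two inequalities prove \eqref{eq:goal} for all $\kappa$ below some $\kappa_0>0$, which depends only on the law of the amplitudes.

\medskip\noindent\textbf{Step 3.} Let $\kappa_0\le\kappa\le1$. Proposition \ref{prop:depth} with $j=1$ gives $\av L\le C(\av\delta+1)+o(1)$. By \eqref{eq:balance} and \eqref{eq:Z}, $\av\delta\le C\av L/\tau+Ce^\tau+o(1)$. Taking $\tau$ to be a large constant proves \eqref{eq:goal} in this range too.

\medskip\noindent\textbf{Step 4.} By \eqref{eq:goal} and Fatou's lemma, $\E[-\lambda_\kappa(f_0)]\le C$ whenever $f_0(1,1)\neq0$. The constant depends on neither $f_0$ nor $\kappa$.

Now let $f_0\ne0$ be arbitrary. For $n\ge4$, Lemma \ref{lem:four} shows that $f_n(1,1)\ne0$ almost surely. Moreover $\lambda_\kappa(f_0)$ is the exponent of $f_n$ under $T_n,T_{n+1},\dots$, and these operators are independent of $\mathcal F_n$. Hence
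\[
\E[-\lambda_\kappa(f_0)\mid\mathcal F_n]\le C\qquad\text{for all }n\ge4 .
\]
Letting $n\to\infty$, martingale convergence gives $\lambda_\kappa(f_0)\ge-C$ almost surely.
\end{proof}

\begin{thebibliography}{BCZG23}

\bibitem[Bat59]{Bat59} G.~K. Batchelor, \emph{Small-scale variation of convected quantities like temperature in turbulent fluid. Part 1}, J. Fluid Mech. 5 (1959).

\bibitem[BBPS21]{BBPS21} J.~Bedrossian, A.~Blumenthal, and S.~Punshon-Smith, \emph{Almost-sure enhanced dissipation and uniform-in-diffusivity exponential mixing for advection-diffusion by stochastic Navier--Stokes}, Probab. Theory Related Fields 179 (2021).

\bibitem[BC26]{BC26} A.~Blumenthal and W.~Cooperman, \emph{Sparse power spectrum for passive scalars under Pierrehumbert flow}, arXiv:2610.31241.

\bibitem[BCZG23]{BCZG23} A.~Blumenthal, M.~Coti Zelati, and R.~Gvalani, \emph{Exponential mixing for random dynamical systems and an example of Pierrehumbert}, Ann. Probab. 51 (2023).

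\bibitem[CC]{CC} R.~Chemnitz and D.~Chemnitz, \emph{Mixing at the Batchelor scale for white-in-time flows}, arXiv preprint.

\bibitem[CIS25]{CIS25} W.~Cooperman, G.~Iyer, and S.~Son, \emph{A Harris theorem for enhanced dissipation, and an example of Pierrehumbert}, Nonlinearity 38 (2025).

\bibitem[DD25]{DD25} J.~DeWitt and D.~Dolgopyat, \emph{On equivalence of quenched and annealed statistical properties for conservative IID random dynamical systems}, arXiv preprint, 2025.

\bibitem[DKK04]{DKK04} D.~Dolgopyat, V.~Kaloshin, and L.~Koralov, \emph{Sample path properties of the stochastic flows}, Ann. Probab. 32 (2004).

\bibitem[HPRY24]{HPRY24} M.~Hairer, S.~Punshon-Smith, T.~Rosati, and J.~Yoo, \emph{Lower bounds on the top Lyapunov exponent for linear PDEs driven by the 2D stochastic Navier--Stokes equations}, arXiv preprint, 2024.

\bibitem[HV05]{HV05} P.~H. Haynes and J.~Vanneste, \emph{What controls the decay of passive scalars in smooth flows?}, Phys. Fluids 17 (2005).

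\bibitem[Her83]{Her83} M.~Herman, \emph{Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2}, Comment. Math. Helv. 58 (1983).

\bibitem[MD18]{MD18} C.~J. Miles and C.~R. Doering, \emph{Diffusion-limited mixing by incompressible flows}, Nonlinearity 31 (2018).

\bibitem[Pie94]{Pie94} R.~T. Pierrehumbert, \emph{Tracer microstructure in the large-eddy dominated regime}, Chaos Solitons Fractals 4 (1994).

\bibitem[Poo96]{Poo96} C.-C. Poon, \emph{Unique continuation for parabolic equations}, Comm. Partial Differential Equations 21 (1996).

\bibitem[Row25]{Row25} K.~Rowan, \emph{Superexponential dissipation enhancement on $\TT^d$}, arXiv preprint, 2025.

\bibitem[Row26]{Row26} K.~Rowan, \emph{An AI-discovered smooth random fast dynamo on $\TT^3$}, arXiv:2608.20105.

\bibitem[Rue82]{Rue82} D.~Ruelle, \emph{Characteristic exponents and invariant manifolds in Hilbert space}, Ann. of Math. 115 (1982).

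\bibitem[Sta26]{Sta26} D.~Stacy, \emph{Lyapunov exponents for passive scalars in white-in-time flows}, arXiv:2609.26588.

\bibitem[Tit86]{Tit86} E.~C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, 2nd ed., Oxford University Press, 1986.

\end{thebibliography}

\end{document}
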